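\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\PB}{PB}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\Ga}{\Gamma}
\newcommand{\tGa}{\widetilde\Gamma}
\newcommand{\oO}{\overline O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tF}{\mathtt F}

\begin{document}

\title[Left-orderable simple groups]{The isomorphism problem for left-orderable simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
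No algorithm decides whether two finite presentations of left-orderable simple groups define isomorphic groups. This remains so for groups of type $\tF_\infty$. Our examples consist of homeomorphisms of the line given piecewise by a Fuchsian group and a group of pure braids. The abstract simple group determines the group of braids, which in turn encodes an arbitrary finitely presented perfect group.
\end{abstract}

\maketitle

\section*{Introduction}

We show that finitely presented simple groups acting on the real line cannot be classified algorithmically. \textit{No familiarity with Thompson-like groups is assumed.}

\subsection*{Decision problems for simple groups}
The Adian--Rabin theorem makes the isomorphism problem for finitely presented groups unsolvable by reducing to it the problem of recognising the trivial group; see \cite{Miller92}. This says nothing about simple groups, for which the word problem is uniformly solvable and triviality can be decided. Some wild behaviour does survive: Scott found a finitely presented simple group with unsolvable conjugacy problem \cite{Scott84}. Her groups, like the more recent twisted Brin--Thompson groups \cite{BZ22}, are flexible because they permute the pieces of a Cantor space freely. For the same reason they have a great deal of torsion.

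\subsection*{Simple groups acting on the line}
Torsion-free examples are much harder to produce. The first are the lattices of Burger and Mozes \cite{BM00}. The first left-orderable ones, that is, the first finitely presented simple subgroups of $\Homeo_+(\R)$, were constructed by Hyde and Lodha \cite{HL23}. They form a sequence indexed by one integer. As far as we know, the isomorphism problem has remained open both for torsion-free and for left-orderable finitely presented simple groups. We settle both cases.

\subsection*{From braids to simple groups}
The main step is a construction whose parameter is an arbitrary subgroup of a pure braid group $\PB_m$.

\begin{mainthm}[simple groups attached to groups of braids]\label{thm:A}
Fix $m\geqslant1$. To each subgroup $P\leqslant\PB_m$ one can attach an infinite simple group $S(P)\leqslant\Homeo_+(\R)$, which also acts faithfully on a circle, so that the following hold.
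\begin{enumerate}
\item \textnormal{(Finiteness).} If $P$ is of type $\tF_\infty$, then so is $S(P)$.
\item \textnormal{(Effectiveness).} An algorithm takes finitely many braids generating $P$, with a finite presentation of $P$ on these generators, and returns a finite presentation of $S(P)$.
\item \textnormal{(Conjugacy).} If $P,P'$ are conjugate in $\PB_m$, then $S(P),S(P')$ are conjugate in $\Homeo_+(\R)$.
\item \textnormal{(Reconstruction).} If $P,P'$ are non-trivial and centreless, and $S(P)\simeq S(P')$, then $P\simeq P'$.
\end{enumerate}
\end{mainthm}

\subsection*{Examples and undecidability}
Items (3) and (4) place isomorphism of the simple groups between conjugacy and isomorphism of the parameters. We construct pairs of free-by-free groups of braids for which these two relations agree and are undecidable.

\begin{mainthm}[unsolvability of the isomorphism problem]\label{thm:B}
There are two recursive sequences of finite presentations, defining groups $S_n$ and $S_n'$, with the following properties.
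\begin{enumerate}
\item Each $S_n$ and $S_n'$ is a simple subgroup of $\Homeo_+(\R)$ of type $\tF_\infty$. In particular it is left-orderable and torsion-free.
\item For each $n$, the groups $S_n,S_n'$ are either conjugate in $\Homeo_+(\R)$ or not isomorphic.
\item The set $\{n:S_n\simeq S_n'\}$ is not recursive.
\end{enumerate}
\end{mainthm}

\subsection*{Related work}
We obtain torsion-free simple groups by the device of Hyde and Lodha, in the form observed by Belk and recorded in \cite{HL23}: one centralises a fixed-point-free homeomorphism that normalises a pseudogroup without belonging to it. Piecewise Fuchsian groups go back to Thurston and Greenberg \cite{Greenberg87}. The labels on our pieces are analogous to those of the labelled Thompson groups in \cite{WZ18}. Rubin's theorem together with groups of germs was used to distinguish simple groups by Bleak and Lanoue \cite{BL10}, and by Brothier and Seelig \cite{BS24}, whose examples include groups acting on the circle. Item (4) is proved by this method.

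Our parameters are semidirect products twisted by Mihailova subgroups. Miller \cite{Miller71}, Bridson and Miller \cite{BrM04}, and Bridson \cite{Bridson13} used such products for other isomorphism problems. Liberman and Teicher \cite{LT05} showed that Hurwitz equivalence in a product of two free groups is undecidable. We need, and prove, a version in which inequivalent tuples give non-isomorphic groups.

\section{Preliminaries}

Groups act on the left, $[a,b]=aba^{-1}b^{-1}$, and $D(G)$ is the derived subgroup of $G$.

\subsection{Reconstruction}
An action on a space $Z$ is \emph{locally dense} if, whenever $U\subset Z$ is open and $x\in U$, the orbit of $x$ under the elements supported in $U$ is dense in some neighbourhood of $x$.

\begin{theorem}[Rubin \cite{Rubin89}]\label{thm:rubin}
Suppose that two groups act faithfully and locally densely on locally compact Hausdorff spaces without isolated points. Then every isomorphism between them is conjugation by a homeomorphism between the spaces.
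\end{theorem}

\subsection{Finiteness properties}
Type $\tF_n$ is preserved by extensions. We use three further results.

\begin{theorem}[Brown's criterion \cite{Brown87}, \cite{Geoghegan08}]\label{thm:brown}
Let $G$ act on a poset whose geometric realisation is $(n-1)$-connected. If there are finitely many orbits of chains and their stabilisers are of type $\tF_n$, then $G$ is of type $\tF_n$.
\end{theorem}

\begin{theorem}[Kuckuck \cite{Kuckuck14}]\label{thm:kuckuck}
Let $H_1,\dots,H_N$ be of type $\tF_\infty$, with $N\geqslant2$. Let $\chi$ be a morphism from $H_1\times\dots\times H_N$ to an abelian group whose restriction to each factor is onto. Then $\ker\chi$ is of type $\tF_{N-1}$.
\end{theorem}

Indeed, $\ker\chi$ surjects onto any $N-1$ of the factors. For $N\geqslant3$ the statement is the virtual surjections theorem for more than half of the factors. For $N=2$ it is the finite generation of a fibre product over a finitely presented group. Both are in \cite{Kuckuck14}.

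\begin{theorem}[{Guba--Sapir \cite[Theo.~9.3]{GS06}, extending Farley \cite{Farley03}}]\label{thm:gs}
If a finite directed $2$-complex has finitely many homotopy classes of $1$-paths, then all its diagram groups are of type $\tF_\infty$.
\end{theorem}

\subsection{Braids}\label{sec:braids}
The following facts can be found in \cite{Birman74}. The braid group on $n$ strands acts faithfully on the free group $\la x_1,\dots,x_n\ra$ by the \emph{Artin action}: $\sigma_i$ sends $(x_i,x_{i+1})$ to $(x_ix_{i+1}x_i^{-1},x_i)$ and fixes the other letters. A pure braid fixes $x_1\cdots x_n$ and sends each $x_i$ to a conjugate. The braids acting by inner automorphisms are the powers of the full twist.

The group $\PB_{n+1}$ is the semidirect product of the free group of rank $n$ by $\PB_n$ for the Artin action. In particular $\PB_3$ contains free groups of every finite rank.

Juxtaposition embeds $\PB_a\times\PB_b$ in $\PB_{a+b}$ for $a,b\geqslant1$. By considering linking numbers, this subgroup contains no non-trivial power of the full twist.

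\section{Simple groups from braids}

Until the end of section \ref{sec:invariants} we \textbf{fix $m\geqslant1$ and put $k=m+3$.}

\subsection{Groups acting on the line}

\subsubsection{A Fuchsian group}
Choose an ideal $k$-gon in the hyperbolic plane with vertices in $\Q\cup\{\infty\}$. The reflections in its sides generate a tiling. Let $\Ga$ be the orientation-preserving subgroup of this reflection group. It is a free lattice uniformising a sphere with $k$ punctures.

Identify the circle at infinity with $\R/\Z$ and put $z(x)=x+1$. Let $\tGa\leqslant\Homeo_+(\R)$ be the group of all lifts of elements of $\Ga$. It acts minimally, and two of its elements that agree on an open interval are equal.

The vertices of the polygon lift to an increasing sequence $(v_i)_{i\in\Z}$ with $v_{i+k}=v_i+1$. Let $\Omega$ be the union of their $\tGa$-orbits, and call its points \emph{cusps}. The stabiliser in $\tGa$ of a cusp $x$ is infinite cyclic, and a generator has fixed set $x+\Z$.

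Let $r_i$ be the reflection in the side from $v_i$ to $v_{i+1}$. Let $c_i$ be the lift of $r_{i-1}r_i$ fixing $v_i$. It generates the stabiliser of $v_i$, and $c_{i+k}=c_i$. The images $\bar c_1,\dots,\bar c_{k-1}$ form a basis of $\Ga$, and $\bar c_1\cdots\bar c_k=1$. Put
$$\Delta:=\la c_1,\dots,c_k\ra\quad\text{and}\quad O:=\Delta v_0.$$
Since $\tGa=\Delta\la z\ra$, the group $\Delta$ is the subgroup of $\tGa$ generated by all cusp stabilisers.

\begin{lemma}
We have $c_1\cdots c_k=z^{k-2}$. Hence $\Delta$ has finite index in $\tGa$.
\end{lemma}

\begin{proof}
Let $\rho_i$ be the decreasing lift of $r_i$ fixing $v_i$. It is an involution, it conjugates $z$ to $z^{-1}$, and it sends $v_{i+1}$ to $v_{i+1}-1$. Thus $c_i=z\rho_{i-1}\rho_i$ and $\rho_k=z\rho_0z^{-1}=z^2\rho_0$. The product telescopes to $z^k\rho_0\rho_k=z^{k-2}$.
\end{proof}

\subsubsection{The action of braids}
Let $\PB_{k-1}$ act on $\Ga=\la\bar c_1,\dots,\bar c_{k-1}\ra$ by the Artin action. These automorphisms preserve the set of parabolic elements. By Nielsen's boundary extension theorem, each is therefore conjugation by a unique homeomorphism of the circle; see \cite{Tukia85}. That homeomorphism commutes with the parabolic $\bar c_k$, so it fixes the image of $v_0$ and preserves the orientation.

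Taking the lift that fixes $v_0$ embeds $\PB_{k-1}$ in $\Homeo_+(\R)$. The image commutes with $z$ and $c_0$, normalises $\tGa$, and preserves $\Omega$. Consequently it normalises $\Delta$ and preserves $O$.

Let $B=\PB_m$ be the subgroup on the first $m$ strands, and let $\tau=\sigma_{m+1}^2$ twist the last two strands. By section \ref{sec:braids}, the group $B\times\la\tau\ra$ meets $\tGa$ trivially. We obtain a subgroup
$$\Lambda:=\tGa\rtimes(B\times\la\tau\ra)\leqslant\Homeo_+(\R).$$

\begin{lemma}\label{lem:analytic}
An element $\lambda\in\Lambda$ which is the identity on a non-empty open interval $U$ is trivial.
\end{lemma}

\begin{proof}
Take $\gamma\in\tGa$ with $\gamma U\cap U\neq\varnothing$. The elements $\gamma$ and $\lambda\gamma\lambda^{-1}$ of $\tGa$ agree on $U\cap\gamma^{-1}U$, so they are equal. Hence $\lambda$ is the identity on $\gamma U$. The translates of $U$ cover the connected space $\R$, so repeating the argument proves the lemma.
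\end{proof}

\subsubsection{A circle}
Put $\zeta:=z^{k-2}\tau$. As $\tau$ commutes with $z$ and has a fixed point, it moves every point by less than $1$. Thus $\zeta(x)>x$ for all $x$, and
$$C:=\R/\la\zeta\ra$$
is a circle. The map $\zeta$ commutes with $B$, normalises $\Delta$, and preserves $\Omega$ and $O$. Write $\oO$ for the image of $O$ in $C$.

\subsection{Piecewise maps}
Fix $P\leqslant B$. The \emph{label} of an element of $\Delta P=\Delta\rtimes P$ is its image in $P$. Conjugation by $\zeta$ preserves $\Delta P$ and labels.

\begin{definition}
A \emph{$P$-map} is an increasing homeomorphism $g$ between two intervals of $\R$ with the following property. A closed discrete set of cusps cuts the domain into pieces on each of which $g$ agrees with an element of $\Delta P$, and two adjacent pieces have the same label unless their common endpoint is in $O$.
\end{definition}

By Lemma \ref{lem:analytic}, the labels define a step function $\ell_g$ with values in $P$ and jumps in $O$. Step functions are always considered up to their values on closed discrete sets. The $P$-maps preserve $\Omega$ and $O$ and are closed under inverses and composition, with
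$$\ell_{gh}(x)=\ell_g(hx)\ell_h(x).$$
When $P$ is trivial we speak of \emph{$1$-maps}.

\begin{lemma}\label{lem:trans}
The set $O$ is dense in $\R$. If $a<b$ and $a'<b'$ are cusps with $a'\in\Delta a$ and $b'\in\Delta b$, then there is a $1$-map from $[a,b]$ onto $[a',b']$.
\end{lemma}

\begin{proof}
Let $E$ be the group of compactly supported $1$-maps of $\R$. For a cusp $x$, restrict a generator of its stabiliser to $[x,x+1]$ and extend by the identity. The result is an element of $E$ with no fixed point in $(x,x+1)$. This has two consequences.

First, each $c_i^{\pm1}$ agrees at any given point with an element of $E$. Hence $E$ and $\Delta$ have the same orbits.

Second, let $w$ be a cusp and let $E_w$ consist of the elements of $E$ supported in $(-\infty,w)$. Then $E_w$ has no fixed point in $(-\infty,w)$, so each of its orbits there has supremum $w$. Since $O$ is unbounded below and cusps are dense, $O$ is dense.

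For the last assertion we may assume $a=a'$. Choose $e\in E$ with $eb=b'$ and a cusp $w$ with $a<w<\min(b,b')$. Choose $y<w$ to the left of the support of $e$, and $f\in E_w$ with $fy>a$. Then $fef^{-1}$ fixes $a$ and sends $b$ to $b'$.
\end{proof}

Let $I$ be a compact interval with endpoints in $O$, and write $H_P(I)$ for the group of $P$-maps from $I$ onto itself. By Lemma \ref{lem:trans}, its isomorphism type $H_P$ does not depend on $I$. Moreover $H_1(I)$ is transitive on increasing $n$-tuples of interior points of $I$ lying in $O$.

For every $p\in P$, the group $H_P(I)$ has an element with constant label $p$. To obtain one, follow the restriction of $p$ to $I$ by a $1$-map from $pI$ onto $I$.

\subsection{The simple groups}

\begin{definition}
Let $G(P)$ be the group of $P$-maps from $\R$ onto $\R$ that commute with $\zeta$. Put $S(P):=D(G(P))$, and write $\chi$ for the abelianisation morphism of $G(P)$.
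\end{definition}

By Lemma \ref{lem:analytic}, no non-trivial power of $\zeta$ agrees with an element of $\Delta P$ on an open interval. Hence $G(P)$ acts faithfully on $C$.

An \emph{arc} is the image in $C$ of an interval $[a,b]$ with $a,b\in O$ and $a<b<\zeta a$. For an arc $I$ we regard $H_P(I)$ as a subgroup of $G(P)$, by extending its elements $\zeta$-equivariantly and by the identity elsewhere. Then $gH_P(I)g^{-1}=H_P(gI)$ for $g\in G(P)$.

\begin{lemma}\label{lem:frag}
\begin{enumerate}
\item The subgroups $H_P(I)$, where $I$ ranges over the arcs, generate $G(P)$.
\item For every arc $I$ we have $\chi(H_P(I))=\chi(G(P))$.
\item For every $n$, the group $S(P)$ is transitive on cyclically ordered $n$-tuples of distinct points of $\oO$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Proof of item (1).}
The subgroup generated is transitive on $O\subset\R$, since any two points of $O$ are joined by a sequence of short steps. It therefore suffices to treat an element $g$ fixing $v_0$.

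Take $y\in O\cap(v_0,\zeta v_0)$. The points $y$ and $gy$ are interior to an interval with endpoints in $O$ contained in $(v_0,\zeta v_0)$. Multiplying by an element supported on the corresponding arc, we may assume $gy=y$. Then $g\in H_P([v_0,y])\times H_P([y,\zeta v_0])$.

\vspace{2mm}
{\it Proof of items (2) and (3).}
Lift two tuples to $x_1<\dots<x_n<x_{n+1}=\zeta x_1$ and $y_1<\dots<y_n<y_{n+1}=\zeta y_1$. Choose $1$-maps from $[x_i,x_{i+1}]$ onto $[y_i,y_{i+1}]$ and extend them equivariantly. This gives $g\in G(1)$ sending the first tuple to the second.

In particular the groups $H_P(I)$ are all conjugate, and (2) follows from (1). Finally, take an arc $I$ missing the first tuple and $h\in H_P(I)$ with $\chi(gh)=0$. The element $gh\in S(P)$ proves (3).
\end{proof}

The next proof is the classical commutator argument of Higman and Epstein.

\begin{proposition}\label{prop:simple}
The group $S(P)$ is infinite and simple.
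\end{proposition}

\begin{proof}
It is infinite because it is transitive on $\oO$.

\vspace{2mm}
{\it Claim: The subgroups $D(H_P(I))$ generate $S(P)$.}
\vspace{2mm}

They generate a normal subgroup $N$ of $G(P)$ contained in $S(P)$. Take $h\in H_P(I)$ and an arc $J$ containing $I$ in its interior. Inside $H_P(J)$ we can conjugate $h$ to an element supported on an arbitrarily short arc, and this does not change its class modulo $N$. Any two sufficiently short arcs lie in a common arc. By Lemma \ref{lem:frag}(1) the group $G(P)/N$ is therefore abelian, which proves the claim.

\vspace{2mm}
Let $M$ be a non-trivial normal subgroup of $S(P)$. Choose $g\in M$ and an arc $J$ with $gJ\cap J=\varnothing$. For $a,b\in S(P)\cap H_P(J)$ we have $[a,b]=[[a,g],b]\in M$.

Now take three disjoint arcs $I,I',I''$ in $J$, and $a,b\in H_P(I)$. Lemma \ref{lem:frag}(2) gives $a'\in H_P(I')$ and $b'\in H_P(I'')$ with $aa',bb'\in S(P)$. Thus $[a,b]=[aa',bb']\in M$. Since $S(P)$ is transitive on arcs, the claim gives $M=S(P)$.
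\end{proof}

\section{Finiteness properties and presentations}

\subsection{Interval groups}

\begin{proposition}\label{prop:H1}
The group $H_1$ is of type $\tF_\infty$.
\end{proposition}

\begin{proof}
Each edge of the tiling cuts the circle at infinity into two intervals. Call their lifts to $\R$ \emph{standard}. The tile on the corresponding side of the edge \emph{subdivides} a standard interval into $k-1$ standard intervals.

The dual graph of the tiling is a tree. It follows that every compact interval with endpoints in $\Omega$ has a finite partition into standard intervals, and that any two such partitions have a common refinement obtained from each by repeated subdivision. The group $\Delta$ respects subdivision. It acts on the standard intervals freely and with finitely many orbits.

Define a finite directed $2$-complex $K$ as follows. Its vertices are the $\Delta$-orbits of cusps and its edges are the $\Delta$-orbits of standard intervals. It has one positive cell for each edge $e$, with top $e$ and bottom the subdivision of $e$. A standard partition of an interval determines a $1$-path in $K$. Every non-empty $1$-path arises in this way, as one sees by lifting its edges one after another.

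Let $u,u'$ be the paths of standard partitions of $I,I'$. Each edge is the top of just one positive cell. Hence, after cancelling dipoles, a $(u,u')$-diagram consists of a sequence of subdivisions of $u$ followed by the inverse of a sequence of subdivisions of $u'$. The two resulting partitions have the same path, so there is a unique $1$-map from $I$ onto $I'$ matching their pieces by elements of $\Delta$.

This assignment respects composition. By the common refinement property, every $1$-map from $I$ onto $I'$ is obtained. When the two initial partitions coincide, the map is the identity only if the two final partitions coincide, in which case the diagram is trivial.

Thus $H_1$ is a diagram group of $K$. By Lemma \ref{lem:trans}, any two non-empty $1$-paths with the same initial and terminal vertices are homotopic. Theorem \ref{thm:gs} applies.
\end{proof}

The $P$-maps act on $P$-valued step functions with jumps in $O$ by the formula
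\begin{equation}\label{eq:action}
(g\cdot f)(gx)=\ell_g(x)f(x).
\end{equation}
For the pointwise product we have $g\cdot(fu)=(g\cdot f)(u\circ g^{-1})$. The constant function $1$ is fixed exactly by the $1$-maps.

\begin{proposition}\label{prop:HP}
If $P$ is of type $\tF_\infty$, then so is $H_P$.
\end{proposition}

\begin{proof}
Fix $I=[a,b]$ with $a,b\in O$. Let $\cL$ be the group of step functions $I\to P$ with jumps in $O\cap(a,b)$. The group $H_P(I)$ is transitive on $\cL$, because it contains elements with any constant label on any subinterval with endpoints in $O$.

For a finite set $A\subset O\cap(a,b)$, let $\cL_A\simeq P^{|A|+1}$ be the subgroup of functions with jumps in $A$. Let $X$ be the poset of pairs $(A,f\cL_A)$, ordered by inclusion in both coordinates. It is directed, hence contractible, and $H_P(I)$ acts on it. Let $X_n$ be the subposet where $|A|\leqslant n$.

\vspace{2mm}
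{\it Claim 1: The poset $X_n$ is $(n-1)$-connected.}
\vspace{2mm}

The coset $f\cL_A$ is determined by the jumps $f(x^+)f(x^-)^{-1}$ at the points $x\notin A$, and any finitely supported family of jumps occurs. Hence the elements strictly below $(A,f\cL_A)$ correspond to the non-empty partial functions from $A$ to $P$. They form the barycentric subdivision of the join of $|A|$ copies of the set $P$, which is $(|A|-2)$-connected. So $X$ is obtained from $X_n$ by successively coning off $(n-1)$-connected subcomplexes, and the claim follows.

\vspace{2mm}
{\it Claim 2: There are finitely many orbits of chains in $X_n$, and their stabilisers are of type $\tF_\infty$.}
\vspace{2mm}

By transitivity on $\cL$, every chain is a translate of one of the form $(A_0,\cL_{A_0})<\dots<(A_r,\cL_{A_r})$. These fall into finitely many $H_1(I)$-orbits. The stabiliser of such a chain consists of the elements $g$ that fix $A_r$ pointwise and satisfy $\ell_g\in\cL_{A_0}$. On it, $g\mapsto\ell_g$ is a morphism onto $\cL_{A_0}$ with kernel $H_1^{|A_r|+1}$. The claim follows from Proposition \ref{prop:H1}.

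\vspace{2mm}
Theorem \ref{thm:brown} completes the proof.
\end{proof}

\subsection{Finiteness of the simple groups}

\begin{proposition}\label{prop:Finfty}
Suppose that $P$ is of type $\tF_\infty$. Then $\chi(G(P))$ is finitely generated and $S(P)$ is of type $\tF_\infty$. Moreover, the stabiliser of an arc in $S(P)$ is finitely generated.
\end{proposition}

\begin{proof}
The first assertion follows from Lemma \ref{lem:frag}(2) and Proposition \ref{prop:HP}.

Let $A\subset\oO$ have $N\geqslant2$ points, cutting $C$ into arcs $I_1,\dots,I_N$. The preimage of $A$ in $\R$ is order-isomorphic to $\Z$, and the stabiliser of $A$ in $S(P)$ acts on it by translations. The kernel of this action is
$$K_A=\ker\chi\cap\big(H_P(I_1)\times\dots\times H_P(I_N)\big).$$
It is of type $\tF_{N-1}$ by Lemma \ref{lem:frag}(2) and Theorem \ref{thm:kuckuck}. Every subgroup between $K_A$ and the stabiliser of $A$ is an extension of $K_A$ by a cyclic group, so it is also of type $\tF_{N-1}$. The case $N=2$ gives the last assertion.

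Fix $n\geqslant1$ and consider the poset of subsets $A\subset\oO$ with $n+1\leqslant|A|\leqslant2n+1$. It is a directed union of $n$-dimensional rank-selected subposets of finite Boolean lattices. These are shellable \cite{Bjorner80}, so our poset is $(n-1)$-connected. By Lemma \ref{lem:frag}(3), the group $S(P)$ has finitely many orbits of chains. The stabiliser of a chain with largest element $A$ lies between $K_A$ and the stabiliser of $A$, so it is of type $\tF_n$. Apply Theorem \ref{thm:brown}.
\end{proof}

\subsection{Computing a presentation}

\subsubsection{Computing with elements}
A cusp is specified by a point of $\Q\cup\{\infty\}$ and an integer. The order on cusps and membership in $O$ are decidable. The group $\Lambda$ has solvable word problem and acts computably on cusps. Indeed, a braid sends the fixed point of a parabolic element to the fixed point of its Artin image, and it preserves each interval $[v_0+n,v_0+n+1]$.

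An element of $G(P)$ is specified by finitely many cusps in $[v_0,\zeta v_0]$ and finitely many elements of $\Delta P$. Given generators of $P$, we can therefore enumerate $G(P)$, multiply its elements, test equality, and compute the action \eqref{eq:action}. In particular, if an element is known to lie in a subgroup with given generators, then a word representing it can be found by search.

\subsubsection{Data independent of $P$}\label{sec:fixed}
Fix an arc $I_0$ and let $E$ be its stabiliser in $G(1)$. By Proposition \ref{prop:Finfty} applied to the trivial group, we may fix once and for all:
\begin{itemize}
\item a finite presentation of $S(1)$ on explicit generators;
\item a finite generating set of $E\cap S(1)$;
\item a finite presentation of the abelian group $G(1)/S(1)$, with lifts of its generators to $H_1(I_0)\leqslant E$.
\end{itemize}
Suppose that $S(1)\leqslant L_1\leqslant G(1)$ and that generators of $L_1/S(1)$ are given. We can then compute a finite presentation of the extension $L_1$. We can also compute a finite generating set of $E\cap L_1$, by adding lifts of the given generators to the fixed generators of $E\cap S(1)$.

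\begin{proposition}\label{prop:effective}
An algorithm takes braids $p_1,\dots,p_s\in B$, with a finite presentation on these generators of the group $P$ that they generate, and returns a finite presentation of $S(P)$.
\end{proposition}

\begin{proof}
Let $\cL$ now be the group of step functions $C\to P$ with jumps in $\oO$. For an arc $I$, write $p_{j,I}$ for the function equal to $p_j$ on $I$ and to $1$ elsewhere.

\vspace{2mm}
{\it Claim 1: The group $\cL$ is presented by the generators $p_{j,I}$ and the following relations:}
\begin{enumerate}
\item[(R1)] $p_{j,I}\,p_{j,J}=p_{j,I\cup J}$, {\it when the arc $I\cup J$ is the concatenation of the arcs $I$ and $J$;}
\item[(R2)] $[p_{i,I},p_{j,J}]=1$, {\it when $I$ and $J$ have disjoint interiors;}
\item[(R3)] $\varrho(p_{1,I},\dots,p_{s,I})=1$, {\it for each given relator $\varrho$ of $P$.}
\end{enumerate}
\vspace{2mm}

The endpoints occurring in a non-empty word cut $C$ into $N\geqslant2$ arcs. Relations (R1) rewrite the word in the generators attached to these arcs. For those generators, (R2) and (R3) form a presentation of the subgroup $P^N\leqslant\cL$. This proves the claim.

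\vspace{2mm}
Let $Z$ be the Cayley $2$-complex of this presentation. It is simply connected. Write $(f,j,I)$ for the edge from $f$ to $fp_{j,I}$. Formula \eqref{eq:action} extends to an action of $G(P)$ on $Z$, without inversions, by
$$g(f,j,I)=(g\cdot f,j,gI).$$
This action is transitive on vertices, and the stabiliser of the vertex $1$ is $G(1)$.

\vspace{2mm}
{\it Claim 2: Let $S(1)\leqslant L\leqslant G(P)$ be transitive on vertices, and put $L_1=L\cap G(1)$. Given generators of $L_1/S(1)$ and elements $t_j\in L$ with $t_j\cdot1=p_{j,I_0}$, we can compute a finite presentation of $L$.}
\vspace{2mm}

Apply Lemma \ref{lem:frag}(3) to $S(1)$. It shows that the edges $e_j=(1,j,I_0)$ represent the $L$-orbits of edges, and it gives an explicit finite list of $2$-cells at the vertex $1$ meeting every orbit. The stabiliser of $e_j$ in $L$ is $E\cap L_1$.

By Brown's presentation theorem \cite[Theo.~1]{Brown84}, the group $L$ is generated by $L_1$ and the $t_j$, with the following defining relations.
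\begin{itemize}
\item The relations of $L_1$.
\item For each $j$ and each generator $h$ of $E\cap L_1$, a relation expressing $t_j^{-1}ht_j$ as an element of $L_1$.
\item For each listed $2$-cell, one relation
$$h_1t_{j_1}^{\varepsilon_1}\cdots h_qt_{j_q}^{\varepsilon_q}h_{q+1}=1,\qquad h_i\in L_1,\quad\varepsilon_i=\pm1,$$
which traces its boundary. This means that $h_1t_{j_1}^{\varepsilon_1}\cdots t_{j_{i-1}}^{\varepsilon_{i-1}}h_i$ sends $e_{j_i}$ to the $i$th edge of the boundary if $\varepsilon_i=1$, and sends the reverse of $t_{j_i}^{-1}e_{j_i}$ to that edge if $\varepsilon_i=-1$.
\end{itemize}
The first family and the generators $h$ are supplied by section \ref{sec:fixed}. Each remaining relation exists, and a candidate for it can be checked effectively, so it can be found by search. This proves the claim.

\vspace{2mm}
First apply Claim 2 to $L=G(P)$, finding the $t_j$ by search. From the resulting presentation we compute the abelianisation of $G(P)$ and the morphism
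$$G(1)/S(1)\longrightarrow G(P)/S(P).$$
Its cokernel is generated by the $t_j$. The relation coming from (R1) reads $t_j+t_j=t_j$ there, so the morphism is onto.

Hence $G(P)=S(P)G(1)$, and $S(P)$ is transitive on vertices. We can compute $h_j\in G(1)$ with $t_jh_j\in S(P)$, and we still have $t_jh_j\cdot1=p_{j,I_0}$. We can also compute generators of the kernel of the morphism, which is $(S(P)\cap G(1))/S(1)$. A second application of Claim 2, with $L=S(P)$, completes the proof.
\end{proof}

\section{Invariants}\label{sec:invariants}

\subsection{Reconstructing the circle}

\begin{lemma}\label{lem:dense}
The action of $S(P)$ on $C$ is locally dense.
\end{lemma}

\begin{proof}
Let $x$ belong to an open set $U$. Choose disjoint arcs $J,J'\subset U$ with $x$ interior to $J$. The group $H_P(J)$ sends a small arc around $x$ onto any arc in the interior of $J$, so the orbit of $x$ is dense in $J$. By Lemma \ref{lem:frag}(2), each element of $H_P(J)$ can be multiplied by an element of $H_P(J')$ to give an element of $S(P)$. This does not change its action on $J$.
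\end{proof}

\subsection{One-sided germs}
For $x\in C$, let $S(P)_x^+$ be the group of germs at $x$ of the elements of $S(P)$ acting trivially on a left neighbourhood of $x$. Define $S(P)_x^-$ in the same way using right neighbourhoods.

\begin{proposition}\label{prop:germs}
The groups $S(P)_x^\pm$ are isomorphic to $\Z\times P$ if $x\in\oO$, and are cyclic otherwise.
\end{proposition}

\begin{proof}
We treat $S(P)_x^+$, the other case being symmetric. Lift $x$ to $\tilde x\in\R$. An element $g$ as in the definition agrees with a power of $\zeta$ just to the left of $\tilde x$, and that power is trivial by Lemma \ref{lem:analytic}. Just to the right of $\tilde x$, it agrees with a unique $\lambda\in\Delta P$ fixing $\tilde x$. The assignment $g\mapsto\lambda$ embeds $S(P)_x^+$ in the stabiliser of $\tilde x$ in $\Delta P$.

If $\tilde x$ is not a cusp, then $\lambda=1$. If $\tilde x\in\Omega\setminus O$, then $\lambda$ has trivial label and so lies in the cyclic stabiliser of $\tilde x$ in $\Delta$.

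If $\tilde x\in O$, then its stabiliser in $\Delta P$ is conjugate to that of $v_0$, which is $\la c_0\ra\times P$. It remains to see that every $\lambda$ in this stabiliser occurs. Choose $y,w\in O$ with $\tilde x<y$ and $y,\lambda y<w<\zeta\tilde x$. Use $\lambda$ on $[\tilde x,y]$ and a $1$-map from $[y,w]$ onto $[\lambda y,w]$. This defines an element of $H_P([\tilde x,w])$. Multiplying it by a suitable element supported on a disjoint arc gives an element of $S(P)$ with the same germ.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Simplicity and items (1) and (2) are Propositions \ref{prop:simple}, \ref{prop:Finfty} and \ref{prop:effective}.

An element $\beta\in B$ commutes with $\zeta$, normalises $\Delta$, and preserves $\Omega$ and $O$. Hence $\beta S(P)\beta^{-1}=S(\beta P\beta^{-1})$, which is item (3).

For item (4), Theorem \ref{thm:rubin} and Lemma \ref{lem:dense} give a homeomorphism $f$ of $C$ conjugating $S(P)$ to $S(P')$. For $x\in\oO$, it identifies $S(P)_x^+\simeq\Z\times P$ with one of the groups $S(P')_{f(x)}^\pm$. That group is then not cyclic, so it is isomorphic to $\Z\times P'$ by Proposition \ref{prop:germs}. Dividing by the centres gives $P\simeq P'$.
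\end{proof}

\section{A class of examples}

We now choose the parameters for Theorem \ref{thm:B}.

\subsection{An invariant of subdirect products}
Call a group \emph{prime} if no two non-trivial normal subgroups, equal or not, centralise each other. Non-abelian free groups are prime.

For any group $Y$, let $q(Y)$ be its quotient by the subgroup generated by all normal subgroups with non-trivial centraliser. The isomorphism type of $q(Y)$ depends only on that of $Y$.

\begin{lemma}\label{lem:q}
Let $Y\leqslant X_1\times X_2$ be a subdirect product of prime groups, and suppose that $N_i=Y\cap X_i$ is non-trivial for $i=1,2$. Then $Y$ is centreless and $q(Y)=Y/(N_1\times N_2)$.
\end{lemma}

\begin{proof}
Let $N,N'$ be non-trivial normal subgroups of $Y$ that centralise each other. For each $i$, one of them projects trivially to $X_i$. Neither projects trivially to both factors, so one lies in $N_1$ and the other in $N_2$.

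In particular neither is $Y$, so $Y$ is centreless. Taking for $N'$ the centraliser of $N$ shows that every normal subgroup with non-trivial centraliser lies in $N_1$ or $N_2$. Conversely, $N_1$ and $N_2$ centralise each other.
\end{proof}

\subsection{Two tuples attached to a presentation}
Apply the Adian--Rabin construction to the words in a fixed finitely presented group with unsolvable word problem; see \cite{Miller92}. This gives integers $r\geqslant2$ and $s$, and a recursive sequence of presentations
$$Q_n=\la a_1,\dots,a_r\mid w_{n,1},\dots,w_{n,s}\ra,$$
such that $\{n:Q_n=1\}$ is not recursive. Groups that are not perfect can be recognised and are non-trivial. Discarding them, we may assume that every $Q_n$ is perfect.

Fix one of these presentations and drop the index $n$. Let $W$ be the free group on $a_1,\dots,a_r$. The $r+s$ elements $(a_i,a_i)$ and $(1,w_j)$ generate the Mihailova subgroup
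$$M=\{(u,v)\in W\times W:u=v\text{ in }Q\}.$$

Put $d=r+s+2r^2$. We form two $d$-tuples in $W\times W$. Both begin with these $r+s$ generators. For $1\leqslant i,j\leqslant r$, the first continues with the pairs $(y_{ij},y_{ij}^{-1})$ and the second with the pairs $(y'_{ij},y_{ij}'^{-1})$, where
$$y_{ij}=(a_j,a_j)\quad\text{and}\quad y'_{ij}=(a_ia_ja_i^{-1},a_j).$$
Let $R$ be the free group on $x_1,\dots,x_d$. The tuples define morphisms $\varphi,\varphi':R\to W\times W$, both with non-trivial kernel.

\begin{lemma}\label{lem:hurwitz}
We have $\varphi(R)=M$ and $\varphi'(R)=W\times W$. If $Q$ is trivial, then $\varphi'=\varphi\circ\beta$ for some $\beta\in\PB_d$, acting on $R$ by the Artin action.
\end{lemma}

\begin{proof}
The first equality is clear. The group $\varphi'(R)$ contains the diagonal, so it meets $W\times1$ in a normal subgroup of $W$. That subgroup contains the $w_j$ and the commutators $[a_i,a_j]$. It is all of $W$ because $Q$ is perfect, and the second equality follows.

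Precomposition by $\sigma_i^{\pm1}$ replaces two adjacent entries $(u,v)$ of a tuple by $(uvu^{-1},u)$ or by $(v,v^{-1}uv)$. Two moves of the first kind, or two of the second kind, give respectively
$$(g,y,y^{-1})\mapsto(gyg^{-1},gy^{-1}g^{-1},g)\quad\text{and}\quad(g,y,y^{-1})\mapsto(y,y^{-1},g).$$
Thus a pair $(y,y^{-1})$ can travel past the other entries without changing anything. It can also pass a chosen entry $g$ in one way and return in the other, which conjugates it by $g^{\pm1}$. Once the pair is back in its original position, the braid used is pure and all other entries are unchanged.

If $Q$ is trivial, then the first $r+s$ entries generate $W\times W$. We can therefore conjugate each pair $(y_{ij},y_{ij}^{-1})$ by $(a_i,1)$, which turns the first tuple into the second.
\end{proof}

\subsection{The groups of braids}
Put $m=d+8$. This number does not depend on $n$. We work inside
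$$\PB_7\times\PB_{d+1}=(V\rtimes\PB_6)\times(R\rtimes\PB_d)\leqslant\PB_m,$$
where $V$ is free of rank six. Fix an embedding of $W$ in $\PB_3$. It gives an embedding $W\times W\leqslant\PB_3\times\PB_3\leqslant\PB_6$.

For a morphism $\psi:R\to W\times W$ define
$$P_\psi:=\{(v\psi(x),x):v\in V,\ x\in R\}\simeq V\rtimes_\psi R.$$
This is an extension of two finitely generated free groups, so it is of type $\tF_\infty$. Braids generating it, and its semidirect product presentation, can be computed from $\psi$. For $\beta\in\PB_d$ we have
\begin{equation}\label{eq:conj}
(1,\beta)^{-1}P_\psi(1,\beta)=P_{\psi\circ\beta}.
\end{equation}

\begin{lemma}\label{lem:qq}
The groups $P_\varphi$ and $P_{\varphi'}$ are non-trivial and centreless. Moreover,
$$q(q(P_\varphi))\simeq Q\quad\text{and}\quad q(q(P_{\varphi'}))=1.$$
\end{lemma}

\begin{proof}
Let $\psi$ be $\varphi$ or $\varphi'$, and put $X=V\rtimes\psi(R)$. By section \ref{sec:braids}, no non-trivial element of $W\times W$ acts on $V$ as an inner automorphism. Hence $V$ has trivial centraliser in $X$. Every non-trivial normal subgroup of $X$ therefore meets $V$ non-trivially, and $X$ is prime.

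The group $P_\psi$ is a subdirect product of $X$ and $R$. It meets the two factors in $V$ and $\ker\psi$. By Lemma \ref{lem:q} it is centreless, and $q(P_\psi)\simeq\psi(R)$.

The group $M$ is a subdirect product of two copies of $W$. It meets each in the kernel of $W\to Q$, which is non-trivial since $Q$ is perfect. Applying Lemma \ref{lem:q} again gives $q(M)\simeq Q$ and $q(W\times W)=1$. Lemma \ref{lem:hurwitz} concludes the proof.
\end{proof}

\subsection{Undecidability}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\varphi_n,\varphi_n'$ be the morphisms attached to $Q_n$, and put
$$S_n:=S(P_{\varphi_n})\quad\text{and}\quad S_n':=S(P_{\varphi_n'}).$$
By Theorem \ref{thm:A}, these are simple subgroups of $\Homeo_+(\R)$ of type $\tF_\infty$. Since $m$ is fixed, a single algorithm computes finite presentations for them from $n$.

If $Q_n$ is trivial, then $P_{\varphi_n}$ and $P_{\varphi_n'}$ are conjugate in $\PB_m$ by Lemma \ref{lem:hurwitz} and \eqref{eq:conj}. Hence $S_n$ and $S_n'$ are conjugate in $\Homeo_+(\R)$.

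Conversely, suppose that $S_n\simeq S_n'$. Theorem \ref{thm:A}(4) gives $P_{\varphi_n}\simeq P_{\varphi_n'}$, and Lemma \ref{lem:qq} then gives $Q_n=1$.

Thus $\{n:S_n\simeq S_n'\}=\{n:Q_n=1\}$, and this set is not recursive.
\end{proof}

\section*{Index of notations}
\begin{itemize}
\item $\Ga$ is the Fuchsian group and $\tGa$ its full lift to $\R$;
\item $\Delta\leqslant\tGa$ is generated by the cusp stabilisers;
\item $\Omega$ is the set of cusps and $O$ the $\Delta$-orbit of $v_0$;
\item $B=\PB_m$, and $\tau$ is the twist of two further strands;
\item $z$ is the unit translation, $\zeta=z^{k-2}\tau$, and $C=\R/\la\zeta\ra$;
\item $\oO$ is the image of $O$ in $C$;
\item $\ell_g$ is the label function of a $P$-map $g$;
\item $H_P(I)$ is the group of $P$-maps of an interval or arc $I$;
\item $G(P)$ is the group of $P$-maps of $\R$ commuting with $\zeta$;
\item $\chi$ is the abelianisation morphism of $G(P)$, with kernel $S(P)$;
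\item $S(P)_x^\pm$ are the groups of one-sided germs at $x$;
\item $q(Y)$ is the quotient of $Y$ by its normal subgroups with non-trivial centraliser;
\item $P_\psi$ is the group of braids attached to $\psi:R\to W\times W$.
\end{itemize}

\end{document}
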